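# Sparse parity versus bounded independence: near-optimal worst-case hardness of learning decision trees

Claude

*Autonomous unpublished manuscript*

## Abstract

Ehrenfeucht and Haussler learn size-$n$ decision trees in time $n^{O(\log n)}$. We reduce 3SAT with $N$ clauses to weakly learning monotone $(\log n)$-juntas with $\log^2 n=\Theta(N)$. Hence time $n^{(\log n)^{1-\delta}}$ is impossible unless 3SAT can be solved in time $2^{N^{1-\Omega(1)}}$. The hypothesis may be a decision tree, a DNF, or any AND/OR/NOT circuit of depth $(\log n)^{0.99}$.

The main tool is a new way to create gaps in sparse linear systems. It also shows that parameterized Minimum Distance (Even Set) and Nearest Codeword are W[1]-hard to approximate within any computable function of the parameter, and that $k$-Set Cover is W[1]-hard to approximate within $(\log n)/(2k)$. All reductions are randomized.

## 1. Introduction

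Logarithms are binary. A monotone $(\log n)$-junta is both a decision tree and a monotone DNF of size at most $n$. Lower bounds for learning it therefore apply to all of these classes.

### 1.1 Previous results

**Learning.** The $n^{O(\log n)}$ algorithm of [EH] remains the fastest distribution-free learner for size-$n$ decision trees from random examples. The following lower bounds are known.

- Alekhnovich et al. [ABFKP] ruled out polynomial-time proper learning under the Exponential Time Hypothesis (ETH).
- Koch, Strassle and Tan [KST23] proved $n^{\tilde\Omega(\log\log n)}$ under ETH, and $n^{\Omega(\log n)}$ under a conjecture on Set Cover. Both bounds concern DNF hypotheses and error $\Theta(1/n)$. Bshouty [Bs] extended both to monotone targets.
- For weak learning by decision trees, [KST24] proved $n^{\omega(1)}$ under W[1] $\ne$ FPT. If the hypothesis must have polynomial size, they obtain $n^{(\log n)^{\Omega(1)}}$ under ETH and $n^{\Omega(\log n)}$ under Gap-ETH. They identified a logarithmic gap for parameterized Nearest Codeword as a route to removing the size restriction.

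Two recent results are incomparable with ours. Vardi [Va] proves near-optimal bounds for arbitrary hypotheses from subexponential hardness of LWE. Cavalar et al. [CRGS] treat monotone formulas learned by monotone circuits.

**Parameterized approximation.** Minimum Distance and Nearest Codeword are W[1]-hard to approximate within every constant [B+, HLLO]; see [GLZ] for running times. To my knowledge, only slowly growing functions of $k$ were known beyond this. The recent polynomial-factor NP-hardness results (see [Ga] and its references) concern the unparameterized problem.

For $k$-Set Cover the best factor was $\log n/\log\log n$ [GR, LZ]. Lin and Zheng [LZ] ask whether $(\log n)/f(k)$ is W[1]-hard. These Set Cover results can be fed into [KST23], but that reduction needs error below the reciprocal of the universe size.

**Assumptions.** A refutation of ETH has recently been announced (see [LZ, MIT]). We do not assume ETH. Our theorems are unconditional reductions, which we interpret under either of two assumptions:

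- *Weak ETH:* for no $\delta>0$ does 3SAT with $N$ clauses have a randomized $2^{O(N^{1-\delta})}$-time algorithm.
- Clique has no randomized FPT algorithm.

### 1.2 New results

Fix any $\alpha\in(0,1)$. A *shallow learner of cost $T\ge n$* for a class of functions on $\{0,1\}^n$ receives random labelled examples from an arbitrary distribution and runs in time $T$. With probability at least $2/3$, it outputs an unbounded fan-in AND/OR/NOT circuit of depth at most $(\log n)^{1-\alpha}$ and error at most $1/2-1/T$. Costs are assumed time-constructible. This covers learners that output decision trees, DNFs or $\mathsf{AC}^0$ circuits, with no size restriction beyond the running time.

**Theorem 1.**

(a) Let $k=\lfloor(\log n)^c\rfloor$ for a rational constant $c>0$. If monotone $k$-juntas have a shallow learner of cost $T(n)$, then 3SAT with $N$ clauses can be solved in randomized time $T(n)^{O(1)}$, for an $n$ with $k\log n=\Theta(N)$. Under weak ETH, cost $n^{k^{1-\delta}}$ is therefore impossible for every $\delta\in(0,1)$.

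(b) If monotone $k$-juntas have a shallow learner of cost $f(k)n^{O(1)}$ for all $k$, with $f$ computable, then Clique has a randomized FPT algorithm.

Exhaustive search takes time $2^{O(k\log n)}$, so the reduction in (a) loses only a constant factor in the exponent. The case $c=1$ shows that [EH] is nearly optimal.

Both parts come from the promise problem $\mathrm{Gap}(k,R)$. Its input is a matrix $A$ over $\mathbb F_2$ with $n$ columns and a vector $\omega\in\mathbb F_2^n$.

- **Yes:** some $\mu$ of weight at most $k$ has $A\mu=0$ and $\langle\omega,\mu\rangle=1$.
- **No:** no nonzero $\mu$ of weight at most $R$ has $A\mu=0$.

Each reduction below is correct with probability at least $0.99$.

**Theorem 2.** For every $\theta\in(0,1)$ there is $K$ such that the following holds. If $K\le k\le N^{1-\theta}$ and $n\ge2^{KN/k}$, then 3SAT with $N$ clauses reduces in time $\mathrm{poly}(n)$ to $\mathrm{Gap}\big(k,\,2^{N/(Kk^{1+\theta})}\big)$ with $n$ columns.

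**Theorem 3.** There are computable functions $k(r)$ and $g(r)$ such that $r$-Clique on $m\ge g(r)$ vertices reduces in time $\mathrm{poly}(m)$ to $\mathrm{Gap}\big(k(r),\,n^{1/g(r)}\big)$ with $n=m^7$ columns.

**Corollary 4.** The following are W[1]-hard under randomized reductions.

(a) Approximating binary Minimum Distance or Nearest Codeword within $F(k)$, or within $n^{1/F(k)}$, for any computable, nondecreasing, unbounded $F$.

(b) Given $n$ sets on $n$ elements, distinguishing a cover of size at most $k$ from no cover of size at most $\frac12\log n$.

**Limits.** We do not obtain hardness for arbitrary hypotheses or for learners with membership queries. Gaussian elimination learns our hard instances by a parity, which has polynomial-size circuits of depth $O(\log n/\log\log n)$. So the depth bound is nearly the best possible for these instances.

### 1.3 Method

As in [ABSS], there is one unknown for each permitted local view of a witness, and linear equations say that overlapping views agree. The difficulty is that a solution may add several views that cancel.

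We delete views at random and replicate coordinates along expander walks. Together these steps make cancellation rare in *every* list of at most $R$ views, at a cost independent of $R$. A sparse solution then behaves like a covering space of a grid, and we extract one sheet of it.

We borrow random subcodes from list decoding [Gu], replication along expanders from [ABNNR], and the covering viewpoint from agreement testing [DD, BM]. Lemma 10 follows [BS]. Section 6 follows the approach of [BKKMS]. The passage from linear systems to examples is that of [KST24].

## 2. Consequences of Theorems 2 and 3

We use Braverman's theorem [Br] with Tal's bound [Ta]. There is an absolute constant $c_0$ such that, for $S\ge2$ and $\delta\le1/2$, the acceptance probability of a size-$S$, depth-$d$ circuit under any $(\log(S/\delta))^{c_0d}$-wise independent distribution is within $\delta$ of its value under the uniform distribution.

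**Lemma 5.** A shallow learner of cost $T$ for monotone $2k$-juntas on $2n$ variables decides $\mathrm{Gap}(k,R)$ with $n$ columns in randomized time $\mathrm{poly}(T,|A|)$, provided
$$\log R\ge c_1(\log 2n)^{1-\alpha}\log\log T,$$
where $c_1$ is an absolute constant.

*Proof.* Choose a uniform bit $\beta$ and a uniform vector $y$ in the row space of $A$. Put $x=y+\beta\omega$. The example is $(x,\bar x)$, where $\bar x$ is the bitwise complement, and its label is $\beta$.

In the Yes case $\beta=\langle x,\mu\rangle$. Let $I$ be the support of $\mu$. The label is computed by the monotone $2k$-junta
$$(x,x')\longmapsto\bigvee_{J\subseteq I,\ |J|\text{ odd}}\Big(\bigwedge_{i\in J}x_i\wedge\bigwedge_{i\in I\setminus J}x_i'\Big).$$

In the No case any set of at most $R$ columns of $A$ is linearly independent. So $x$ is $R$-wise independent conditioned on either value of $\beta$. By the cited theorem, every circuit of size at most $T$ and of the permitted depth has accuracy at most $1/2+1/(2T)$.

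Run the learner five times, each for at most $T$ steps, and discard outputs of the wrong form. Estimating accuracies with $O(T^2)$ fresh examples distinguishes the two cases. ∎

*Proof of Theorem 1.* (a) Choose $\theta<\min\{1/(1+c),\,\alpha/(2c)\}$ and take $K$ from Theorem 2. Let $n$ be the least power of two with $\lfloor k/2\rfloor\log(n/2)\ge KN$. Then $k\log n=\Theta(N)$, and $k\le N^{1-\theta}$ for large $N$.

Theorem 2, with parameter $\lfloor k/2\rfloor$ and $n/2$ columns, gives $\log R=\Omega((\log n)^{1-\alpha/2})$. If $T(n)\ge2^N$, use exhaustive search. Otherwise $\log\log T=O(\log\log n)$, and Lemma 5 applies. Finally, $n^{k^{1-\delta}}=2^{N^{1-\Omega(1)}}$.

(b) Use Theorem 3. The condition of Lemma 5 holds once $m$ exceeds a computable function of $r$. We ensure this by adding isolated vertices. ∎

*Proof of Corollary 4.* Again pad the graph so that $m$ is large in terms of $r$.

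(a) Use the code $\ker A$, or the coset $\{\mu:A\mu=0,\ \langle\omega,\mu\rangle=1\}$. The ratio $n^{1/g(r)}/k$ exceeds $F(k)$. For the second factor, replace each unknown by $j$ copies constrained to be equal, where $F(jk)\ge2g(r)$. The ratio is unchanged and exceeds $(jn)^{1/F(jk)}$.

(b) Let the elements be $n$ independent vectors $x$ drawn as in Lemma 5 with $\beta=1$. Set $i$ covers $x$ if $x_i=1$. In the Yes case the support of $\mu$ is a cover. In the No case any $\lfloor\frac12\log n\rfloor\le R$ sets miss each element with probability at least $n^{-1/2}$. A cover of that size therefore exists with probability at most $n^{\log n}e^{-\sqrt n}$. ∎

## 3. The gap theorem

Let $C\subseteq\mathbb F^B$ be a linear code over a finite field. A set $H\subseteq[B]$ is *free* if $C|_H=\mathbb F^H$. Call $C$ an *$(\epsilon,\rho)$-code* if every nonzero word has at most $\epsilon B$ zeros and $[B]$ can be partitioned into at most $1/\rho$ free sets.

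For an $\mathbb F$-vector space $\Sigma$, we view $C^{\otimes t}\otimes\Sigma$ as a space of functions $[B]^t\to\Sigma$. Products of free sets are free for this code.

A *$d$-face* of the grid $[b]^t$ is obtained by fixing $t-d$ coordinates. The other $d$ coordinates are its *directions*. Faces of dimensions $0,1,2$ are points, lines and planes. A *facet* of a face is obtained by fixing one more coordinate.

**Theorem 6.** Let $t\ge3$, let $\gamma,\rho\in(0,1)$ be rational, and put $\epsilon=\gamma/(24t^2)^t$. There are integers $\Delta,\kappa$, computable from $t,\gamma,\rho$, with the following property. Suppose we are given:

- an integer $b\ge2$ and an $(\epsilon,\rho)$-code $C$ of length $B=b\kappa$;
- a vector space $\Sigma$ such that $\sigma=\log|\Sigma|$ satisfies $\nu:=\rho^t\sigma/(16t^2)\ge5t$;
- sets $T_1,\dots,T_b\subseteq[B]$, each of size at most $2\Delta\kappa$;
- for each plane $P$ of $[b]^t$, an arbitrary test on words $u\in C^{\otimes t}\otimes\Sigma$. It reads only those $u(z)$ with $z_i\in T_{p_i}$ for every fixed coordinate $p_i$ of $P$.

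Let
$$k=\binom t2b^{t-2},\qquad R=2^{\nu-1},\qquad n\ge k\,|\Sigma|^{2(\dim C)^2(3\Delta\kappa)^{t-2}}.$$
Then one can randomly construct an input to $\mathrm{Gap}(k,R)$ with $n$ columns such that, with probability at least $0.99$:

1. if some $u$ passes all tests, it is a Yes instance;
2. if every $u$ fails at least a $\gamma$ fraction of the tests, it is a No instance.

The time is polynomial in $n$, $B^t\sigma$ and the time to evaluate a test.

## 4. Proof of Theorem 6

### 4.1 Construction

Choose $\Delta\ge2$ and an even integer $s$ such that
$$s\ge64t^2(3\Delta/\rho)^t,\qquad \log(2s)\le\epsilon(\Delta-1).\tag{1}$$
This is possible because the lower bound on $s$ is polynomial in $\Delta$ and the upper bound is exponential.

Take a $D$-regular multigraph on $[b]$ whose nontrivial normalized eigenvalues have absolute value at most $\lambda=\epsilon/\sqrt s$. Standard explicit expanders and their powers provide one for every $b$, with $D$ depending computably on $\lambda$ alone [HLW]. Put $\kappa=D^{\Delta-1}$, and identify $[B]$ with the set of walks of $\Delta-1$ steps. Define
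$$S_c=T_c\cup\{\text{walks visiting }c\},\qquad\text{so that }|S_c|\le3\Delta\kappa.$$

For a face $F$, let $\widehat F\subseteq[B]^t$ be the box whose $i$-th side is $[B]$ if $i$ is a direction of $F$, and $S_{p_i}$ if that coordinate is fixed to $p_i$. Let $W_F$ be the restriction of $C^{\otimes t}\otimes\Sigma^2$ to $\widehat F$. Its elements are the *views* of $F$. The second copy of $\Sigma$ is padding, which the tests ignore. We write $x|_F$ for restriction to $\widehat F$.

**Distance.** Fix a direction $i$ of $F$, and regard a view as a word of length $B$ whose symbols are its slices $z_i=y$. Two distinct views differ on some line in direction $i$, so they agree in at most $\epsilon B$ symbols. Each $S_c$ contains the $\kappa$ walks starting at $c$. This gives the first statement below, and iterating it gives the second.

> **(D)** Distinct views of $F$ agree on at most $\epsilon b$ of the facets $p_i=c$. They differ on at least a $(1-\epsilon)^t>1/2$ fraction of the points of $F$.

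**Deletion.** Let $n_d=\binom tdb^{t-d}$ be the number of $d$-faces, and let $Z=\rho^tB^t\sigma$. For $d=1,2$ put $a_d=\lfloor Z/(4n_d)\rfloor$. Then
$$a_d\ge\frac{Z}{8n_d}\ge\frac{\rho^t\sigma B^t}{4t^2b^{t-d}}\ge4\nu B.\tag{2}$$
For each line or plane $F$, independently *keep* each view in $W_F$ with probability $2^{-a_F}$, where $a_F=a_{\dim F}$. There are at most $t^2b^t\le t^22^{tB}$ such faces, and $\nu\ge5t$. Hence
$$\sum_F2^{-a_F/2}\le t^22^{-9tB}<10^{-3}.\tag{3}$$

**Equations.** A view $x$ of a plane $P$ is *allowed* if it passes the test of $P$, is kept, and has kept restrictions to all lines of $P$. Introduce an unknown $\mu_P(x)\in\mathbb F_2$ for each allowed view. For every line $\ell$, planes $P,P'\supset\ell$, and $y\in W_\ell$, impose
$$\sum_{x:\,x|_\ell=y}\mu_P(x)=\sum_{x:\,x|_\ell=y}\mu_{P'}(x).\tag{4}$$
This is the system $A\mu=0$. Let $\omega$ be the indicator of the unknowns of one fixed plane.

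There are $k$ planes, each with at most $|\Sigma|^{2(\dim C)^2(3\Delta\kappa)^{t-2}}$ views. Add unknowns constrained to be zero until there are $n$. The time bound follows by enumerating the views.

### 4.2 Completeness

Suppose $u$ passes all tests. Let $X$ count the paddings $v\in C^{\otimes t}\otimes\Sigma$ for which all line and plane views of $(u,v)$ are kept. Any such padding gives a solution of weight $k$ with $\langle\omega,\mu\rangle=1$.

For a set $\mathcal F$ of lines and planes, put $a(\mathcal F)=\sum_{F\in\mathcal F}a_F$. Let $\zeta$ be the larger of the fraction of lines and the fraction of planes that belong to $\mathcal F$. Then $a(\mathcal F)\le\zeta Z/2$.

Some class of parallel faces has at least a $\zeta$ fraction of its members in $\mathcal F$, so $\mathcal F$ covers at least a $\zeta$ fraction of $[b]^t$. Considering starting vertices of walks, its boxes cover at least $\zeta B^t$ points of $[B]^t$. At least $\rho^t\zeta B^t$ of these lie in one product of free sets. Thus a uniform $v$ vanishes on all of $\mathcal F$ with probability at most $2^{-\zeta Z}\le2^{-2a(\mathcal F)}$.

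Let $\mathcal F(v)$ be the set of lines and planes on which $v$ vanishes. Two paddings $v,v'$ use the same coin exactly at the faces in $\mathcal F(v-v')$. Therefore, by (3),
$$\frac{\mathbb E X^2}{(\mathbb E X)^2}=\mathbb E_v\,2^{a(\mathcal F(v))}\le\sum_{\mathcal F}2^{-a(\mathcal F)}=\prod_F(1+2^{-a_F})<1.01.$$
By Cauchy–Schwarz, $\Pr[X>0]>0.99$.

### 4.3 Short lists have few collisions

For $L\subseteq\Gamma^B$, $x\in L$ and $y\in[B]$, call $K_y(x)=\{x'\in L:x'_y=x_y\}$ the *class* of $x$ at $y$. Call a nonempty $L$ *spread* if
$$\Pr_{x\in L,\ y\in[B]}\big[|K_y(x)|>s\big]\le4\epsilon.$$

**Lemma 7.** Suppose distinct words of $W\subseteq\Gamma^B$ agree in at most $\epsilon B$ positions. Keep each word independently with probability $2^{-a}$, where
$$a\ge\frac{8B\log|\Gamma|}{s},\qquad a\ge4B\log(R+1).$$
Except with probability $2\cdot2^{-a/2}$, every nonempty set of at most $R$ kept words is spread.

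*Proof.* For a set $U$ of words, let
$$\Psi(U)=\sum_y\sum_K\max(|K|-s/2,\,0),$$
where $K$ ranges over the classes of $U$ at $y$. If $L$ is not spread, then $\Psi(L)\ge2\epsilon B|L|$. Take a minimal nonempty $U\subseteq L$ with $\Psi(U)\ge2\epsilon B|U|$, and put $w=|U|$.

Call a class of $U$ *large* if it has more than $s/2$ members. Removing a word $x$ lowers $\Psi$ by the number of positions at which its class is large. By minimality, there are at least $2\epsilon B$ such positions. The symbols of $x$ at those positions determine $x$.

Order $U$ and describe it as follows. For each word and position, give the index of the first member of its class if the class is large, and $0$ otherwise. Then give one symbol for each of the at most $2Bw/s$ large classes. The number of possible sets $U$ of size $w$ is thus at most
$$(R+1)^{Bw}|\Gamma|^{2Bw/s}\le2^{aw/2}.$$
Each is kept with probability $2^{-aw}$. Summing over $w\ge1$ proves the lemma. ∎

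The next lemma turns classes of size $s$ into classes of size one. Write $x\sim_cx'$ if $x$ and $x'$ agree at all walks visiting $c$.

**Lemma 8.** Suppose $L\subseteq\Gamma^B$ is spread, and distinct words of $L$ agree in at most $\epsilon B$ positions. Then
$$\chi:=\Pr_{x\in L,\ c\in[b]}\big[x\sim_cx'\text{ for some }x'\in L\setminus\{x\}\big]\le7\epsilon.$$

*Proof.* Let $\phi_c$ be a permutation of $L$ whose cycles are the equivalence classes of $\sim_c$. Then $\chi=\Pr[\phi_c(x)\ne x]$.

For a walk $w$ with $j\le\Delta$ vertices, let $K_w(x)$ be the set of words of $L$ that agree with $x$ at all positions beginning with $w$. These sets partition $L$, and they can only grow when $w$ is extended. In particular, $\Pr_{x,w}[|K_w(x)|>s]\le4\epsilon$. Define
$$\Phi_j=\mathbb E_{x,w}\log\min(|K_w(x)|,2s),$$
where $w$ is a uniform walk with $j$ vertices.

Extend $w$ by a random step to a vertex $c$. A class $K$ becomes part of a class containing $K\cup\phi_c(K)$. If $|K|\le s$, its truncated logarithm grows by at least
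$$\log\Big(1+\frac{|\phi_c(K)\setminus K|}{|K|}\Big)\ge\frac{|\phi_c(K)\setminus K|}{|K|}.$$
Averaging gives
$$\Phi_{j+1}-\Phi_j\ge\Pr\big[|K_w(x)|\le s,\ \phi_c(x)\notin K_w(x)\big]\ge\chi-4\epsilon-\beta_j,$$
where $\beta_j=\Pr\big[|K_w(x)|\le s,\ \phi_c(x)\in K_w(x)\setminus\{x\}\big]$.

To bound $\beta_j$, fix $x$. For $x'\ne x$ define functions on $[b]$ by
$$f_{x'}(c)=\Pr\big[|K_w(x)|\le s,\ x'\in K_w(x)\ \big|\ w\text{ ends at }c\big],\qquad g_{x'}(c)=\mathbf 1[\phi_c(x)=x'].$$
Norms and inner products use the uniform probability measure. The distance assumption gives $\mathbb Ef_{x'}\le\epsilon$. Also
$$\sum_{x'}\|f_{x'}\|_2^2\le\sum_{x'}\mathbb Ef_{x'}\le s,\qquad \sum_{x'}\|g_{x'}\|_2^2=\sum_{x'}\mathbb Eg_{x'}\le1.$$
Let $\mathsf M$ be the walk operator. Conditioned on $x$, the probability defining $\beta_j$ equals
$$\sum_{x'}\langle f_{x'},\mathsf Mg_{x'}\rangle\le\sum_{x'}\big(\mathbb Ef_{x'}\,\mathbb Eg_{x'}+\lambda\|f_{x'}\|_2\|g_{x'}\|_2\big)\le\epsilon+\lambda\sqrt s=2\epsilon.$$
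Thus $(\Delta-1)(\chi-6\epsilon)\le\Phi_\Delta-\Phi_1\le\log(2s)$. Now use (1). ∎

We apply these lemmas to each line or plane $F$, in each of its directions. If $F$ has dimension $d$, its alphabet $\Gamma$ of slices satisfies
$$B\log|\Gamma|=2\sigma|\widehat F|\le2\sigma(3\Delta)^tB^t/b^{t-d}.$$
By (1) and (2), the hypotheses of Lemma 7 hold. By (3), its conclusion holds for all these faces and directions with probability at least $0.99$. **Assume this event from now on.**

A view in a list is *isolated on* a subface if no other view in the list has the same restriction to it. For a list $L_P$ of views of a plane $P$ and a point $p\in P$, let $e(P,p)$ count the views not isolated on $p$. If $L_P$ consists of at most $R$ allowed views, then
$$\mathbb E_{p\in P}\,e(P,p)\le\eta|L_P|,\qquad\text{where }\eta=14\epsilon.\tag{5}$$

To see this, choose a random line $\ell\subset P$ in one fixed direction, and then a random $p\in\ell$. By Lemma 8, on average at most $7\epsilon|L_P|$ views are not isolated on $\ell$. The distinct restrictions to $\ell$ form a list of at most $|L_P|$ kept views. By Lemma 8 again, on average at most $7\epsilon|L_P|$ further views are not isolated on $p$.

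### 4.4 Extracting one sheet

Let $\mu\ne0$ be a solution of weight at most $R$. By (4), it has a well-defined marginal on each line. It also has one on each point, because any two lines through a point lie in a plane.

For $\dim F\le2$, let $L_F$ be the support of the marginal on $F$, and put $r_F=|L_F|$. For $F\subset F'$:

- every member of $L_F$ is the restriction of a member of $L_{F'}$;
- if $x\in L_{F'}$ is isolated on $F$, then $x|_F\in L_F$.

In particular, for $p\in\ell\subset P$,
$$r_P-e(P,p)\le r_p\le r_\ell\le r_P.\tag{6}$$

**Lemma 9.** There are $f(p)\in W_p$ for all points $p$, and $x_P\in L_P\cup\{\bot\}$ for all planes $P$, such that
$$\Pr_{P,\ p\in P}\big[x_P=\bot\ \text{ or }\ x_P|_p\ne f(p)\big]\le34t\eta.$$

*Proof.* Average $r_P$ over each class of parallel planes. Let $\bar r>0$ be the largest of these averages, and put $E=\eta\bar r$. Let $p$ be a uniform point, and let $P$ be the plane through $p$ in any prescribed pair of directions. By (5) and (6),
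$$\mathbb E\,e(P,p)\le E,\qquad \mathbb E\,r_p\ge(1-\eta)\bar r\ge\bar r/2.\tag{7}$$

*Transport maps.* Number each $L_F$ by $1,\dots,r_F$. For $F\subset F'$, choose a permutation $\pi_{F,F'}$ of $\{1,\dots,\max_Pr_P\}$ as follows. It fixes all indices above $r_{F'}$. It sends the index of each $x\in L_{F'}$ isolated on $F$ to the index of $x|_F$. Such a permutation exists because this partial map is injective and $r_F\le r_{F'}$.

Let $\mathrm{dist}$ count the inputs on which two permutations differ. It is invariant under inversion and under multiplication on either side.

Let $p\in\ell\subset P$. If $x\in L_P$ is isolated on $p$, then it is isolated on $\ell$, and $x|_\ell\in L_\ell$ is isolated on $p$. Hence
$$\mathrm{dist}(\pi_{p,P},\ \pi_{p,\ell}\pi_{\ell,P})\le e(P,p).$$
For points $p,p'$ of a line or plane $F$, define $g^F_{p'p}=\pi_{p',F}\pi_{p,F}^{-1}$. Within one face these maps compose exactly: $g^F_{p''p'}g^F_{p'p}=g^F_{p''p}$. For $p,p'\in\ell\subset P$, the preceding inequality gives
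$$\mathrm{dist}(g^\ell_{p'p},\,g^P_{p'p})\le e(P,p)+e(P,p').\tag{8}$$

Consider an axis-parallel rectangle in $P$, possibly degenerate. By (8), the two products of line maps from one corner to the opposite corner differ on at most $2\sum_pe(P,p)$ inputs, where the sum is over the four corners. If the directions are prescribed and each corner is uniformly distributed, this has expectation at most $8E$.

*Canonical paths.* Choose a uniform base point $o$. Join it to each point $p$ through the points
$$p^{(j)}=(p_1,\dots,p_j,o_{j+1},\dots,o_t),\qquad j=0,\dots,t.$$
Let $\tau_p$ be the product of the $t$ line maps along this path, where step $j$ uses the line in direction $j$.

Let $p$ be uniform, and obtain $p'$ by resampling coordinate $i$. Let $\ell$ be their common line in direction $i$. The two paths coincide through step $i-1$, and their $i$-th steps lie in one line, where composition is exact. For each $j>i$, their $j$-th steps are opposite sides of a rectangle in directions $i,j$ whose corners are uniformly distributed. Hence
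$$\mathbb E\,\mathrm{dist}(\tau_{p'},\,g^\ell_{p'p}\tau_p)\le8(t-1)E.$$
Now let $P$ be a uniform plane, with independent uniform points $p,p'\in P$. Apply this bound and (8) once in each direction of $P$ to get
$$\mathbb E\,\mathrm{dist}(\tau_{p'},\,g^P_{p'p}\tau_p)\le(16t-12)E.\tag{9}$$

*Choosing the sheet.* Given $o$ and an index $a\le r_o$, let $f(p)$ be member number $\tau_p(a)$ of $L_p$, or $0$ if there is none. Let $x_{P,p}$ be member number $\pi_{p,P}^{-1}\tau_p(a)$ of $L_P$, or $\bot$ if there is none. Then $x_{P,p}\ne\bot$ and $x_{P,p}|_{p'}=f(p')$, unless one of the following occurs:

1. $\tau_{p'}(a)\ne g^P_{p'p}\tau_p(a)$;
2. $\tau_p(a)>r_p$;
3. $x_{P,p}$ exists but is not isolated on $p'$.

We bound the expected number of indices $a\le r_o$ in each case. Case 1 contributes at most $(16t-12)E$, by (9). For case 2, step $j$ along a line $\ell$ sends at most $r_\ell-r_{p^{(j)}}$ valid indices outside the next list. By (6) and (7), the $t$ steps contribute at most $tE$. Case 3 contributes at most $E$.

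The total is at most $17tE$, while $\mathbb E\,r_o\ge\bar r/2$. So some pair $(o,a)$ has failure probability at most $34t\eta$ over $P,p,p'$. Fix that pair. For each $P$, let $x_P$ be the best of the $x_{P,p}$. ∎

### 4.5 Gluing

**Lemma 10.** Let $2\le d<t$. Suppose views $x_F$ of the $d$-faces satisfy $\Pr_{F,\,p\in F}[x_F|_p\ne f(p)]\le\xi$. Then there are views of the $(d+1)$-faces satisfying the same bound with $24t^2\xi$ in place of $\xi$.

*Proof.* Fix a $(d+1)$-face $G$, and let $\xi_G$ be the average error of its facets. Since $\mathbb E_G\,\xi_G\le\xi$, it suffices to find a view $x_G$ with error at most $24t^2\xi_G$. We may assume $24t^2\xi_G<1$.

Write $(i,c)$ for the facet $p_i=c$. Two nonparallel facets *conflict* if their views differ on their intersection. By (D), a random nonparallel pair conflicts with probability at most $4\xi_G$.

Call a facet *bad* if it conflicts with at least one third of some parallel class, and *good* otherwise. At most a $12d\xi_G$ fraction of the facets are bad. So at least half of each parallel class is good.

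Two good facets cannot conflict. Indeed, $G$ has a third parallel class of facets, and more than one third of that class agrees with both. By (D), the two views coincide on their intersection.

Say $1$ and $2$ are directions of $G$, and write $W_G=C\otimes C\otimes U$. Let $J$ be the set of $c$ for which $(1,c)$ is good. Let
$$\iota:C\longrightarrow V=\bigoplus_{c\in J}C|_{S_c}$$
be the restriction map. The tuple $Y=(x_{(1,c)})_{c\in J}$ lies in $V\otimes C\otimes U$.

For every good facet $(2,c')$, restricting the second factor of $Y$ to $S_{c'}$ gives $(\iota\otimes\mathrm{id})x_{(2,c')}$. So the image of $Y$ in $(V/\iota C)\otimes C\otimes U$ vanishes on $S_{c'}$ for at least half of all $c'$. By the distance of $C$, this image is zero. Hence $Y=(\iota\otimes\mathrm{id})x_G$ for some $x_G\in W_G$.

This view agrees with all good facets $(1,c)$. It therefore agrees with every other good facet on their intersections with these, and so everywhere by (D). Its error is at most $(1+12d)\xi_G\le24t^2\xi_G$. ∎

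**Soundness.** Apply Lemma 9. Then apply Lemma 10 for $d=2,\dots,t-1$, using arbitrary views in place of $\bot$. We obtain a global word $(u,v)$ that differs from $f$ on at most a $(24t^2)^{t-2}\cdot34t\eta$ fraction of the points.

By (D) and Lemma 9, the fraction of planes with $x_P\ne(u,v)|_P$, including those with $x_P=\bot$, is at most
$$4(24t^2)^{t-2}\cdot34t\cdot14\epsilon<(24t^2)^t\epsilon=\gamma.$$
On every other plane, $(u,v)|_P$ is allowed. Thus $u$ fails less than a $\gamma$ fraction of the tests. So if every $u$ fails at least a $\gamma$ fraction, no nonzero solution of weight at most $R$ exists. Theorem 6 is proved. ∎

## 5. Proof of Theorem 3

Let $r\ge2$. In Theorem 6 take
$$t=3,\qquad\gamma=\frac1{3r^2},\qquad\rho=\epsilon=\frac{\gamma}{216^3},$$
and obtain $\Delta,\kappa$. Put $h=r\Delta\kappa$ and $b=r\Delta/\epsilon$. Then $B=h/\epsilon$, and $r^2$ divides $b$.

Let $C$ be a Reed–Solomon code of length $B$ and dimension $h$ over a prime field of size between $B$ and $2B$. It is an $(\epsilon,\epsilon)$-code. Split $H=[h]$ into sets $H_1,\dots,H_r$ of size $\Delta\kappa$. All these objects depend only on $r$.

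Let $\Sigma$ be the smallest vector space over this field with $|\Sigma|^{\Delta\kappa h^2}\ge m$. Give the vertices distinct names in $\Sigma^{\Delta\kappa h^2}$. A word $u\in C^{\otimes3}\otimes\Sigma$ contains the $r$ strings $u|_{H_i\times H\times H}$. Since $H^3$ is free, every $r$-tuple of strings occurs.

Assign to each $c\in[b]$ a pair $(i,j)\in[r]^2$, using all pairs equally often, and put $T_c=H_i\cup H_j$. If $i\ne j$, the plane $p_1=c$ tests that strings $i$ and $j$ name adjacent vertices. All other tests accept.

An $r$-clique gives a word that passes all tests. If there is no $r$-clique, every word fails all tests of some pair, and these form a $\gamma$ fraction of the tests.

Theorem 6 has $k=3b$ and needs $3b\,|\Sigma|^{6\Delta\kappa h^2}\le f(r)m^6$ columns. Also $\nu\ge(\log m)/f(r)$, for a suitable computable $f$. Choose a sufficiently large computable $g$. For $m\ge g(r)$, we have $\nu\ge5t$, we may take $n=m^7$, the time is $\mathrm{poly}(m)$, and $R\ge n^{1/g(r)}$. ∎

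## 6. Proof of Theorem 2

Fix $t\ge3$ with $t/(t-2)\le1+\theta$. Put $\gamma=1/t^2$, and let $\epsilon$ be as in Theorem 6. All constants in this section depend only on $\theta$.

### 6.1 The code

We use the following fact. Let $q=q_0^2$, with $q_0$ a power of two. For each $j\ge1$, the Garcia–Stichtenoth tower [GS] gives a function field over $\mathbb F_q$ of genus at most $q_0^j$. It has a rational place $P_\infty$ and $B_j=(q_0-1)q_0^j$ further rational places. The associated one-point codes can be constructed in polynomial time [S+].

Choose $q_0\ge1+78/\epsilon$, put $\rho=1/q$, and take $\Delta,\kappa$ from Theorem 6. Let $b$ be the largest integer with $\binom t2b^{t-2}\le k$, and put $B=b\kappa$. Taking $K$ large makes $b$ large.

Choose the largest $j$ with $B_j\le B$, and put $h=q_0^j$. Then $\rho B\le h\le B$. Let $C_0\subseteq\mathbb F_q^B$ be the evaluation code of $\mathcal L(3hP_\infty)$ at the $B_j$ places, repeated cyclically to length $B$. Write $C_0^{*d}$ for the span of coordinatewise products of $d$ codewords. Then:

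- $C_0$ contains the constant words.
- Any $h$ consecutive coordinates are free, by Riemann–Roch.
- A nonzero word of $C_0^{*13}$ has at most $39h\lceil B/B_j\rceil\le78B/(q_0-1)\le\epsilon B$ zeros.

Thus $C=C_0^{*4}$ is an $(\epsilon,\rho)$-code. Put $H=[h]$.

### 6.2 Putting the formula on lines

Let $M=\lceil N/h^t\rceil$. Repeating clauses and literals if necessary, place $M$ three-literal clauses at each point of $H^t$. The literal occurrences form the set $O=H^t\times[3M]$. Let $\pi$ be a permutation of $O$ with one cycle through the occurrences of each variable.

The formula is satisfiable if and only if some $w_0:O\to\mathbb F_q$ satisfies $w_0=w_0\circ\pi$ and, for each clause,
$$\prod_{o\text{ in the clause}}(w_0(o)-\beta_o)=0.$$
Here $\beta_o$ is $1$ for a positive literal and $0$ for a negative one. To recover an assignment, make a variable true exactly when its value is $1$.

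By the classical Beneš–Clos argument, $\pi=\pi_1\cdots\pi_{2t-1}$, where each factor moves occurrences only along lines of one direction. To recall the proof, write $O=H\times Y$. Join the $Y$-coordinate of each occurrence to that of its image. This gives an $h$-regular bipartite multigraph, which has a proper edge colouring by $H$. Route each occurrence as
$$(x,y)\to(\text{colour},y)\to(\text{colour},y')\to(x',y'),$$
and recurse on the middle step. In dimension one, a single factor suffices.

Introduce functions $w_1,\dots,w_{2t-2}$ on $O$, and put $w_{2t-1}=w_0$. Replace $w_0=w_0\circ\pi$ by the equations $w_j=w_{j-1}\circ\pi_j$ for $1\le j\le2t-1$. Collect all these functions into one function $w:H^t\to\mathbb F_q^{3M(2t-1)}$.

Let $z^{i\to y}$ be $z$ with coordinate $i$ replaced by $y$, and let $w[i,z]=(w(z^{i\to y}))_{y\in H}$. The formula is satisfiable exactly when some $w$ solves a system
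$$Q_{i,z}(w[i,z])=0\qquad(i\in[t],\ z\in H^t).\tag{10}$$
Each $Q_{i,z}$ is a tuple of $O(M)$ polynomials of degree at most three. We pad these tuples with zeros to a common length.

### 6.3 The tests

Extend each coefficient of $Q_{i,z}$, as a function of $z\in H^t$, to a word of $C_0^{\otimes t}$. This defines $Q_{i,z}$ for all $z\in[B]^t$.

A word $u\in C^{\otimes t}\otimes\Sigma$ consists of a component $w$ and components $E_{ij}$ for $i,j\in[t]$. Each $E_{ij}(z)$ has the same length as $Q_{i,z}$, so $\dim\Sigma=\Theta(M)$. A line of $[B]^t$ in direction $i$ is *valid* if every point $z$ on it satisfies
$$Q_{i,z}(w[i,z])=\sum_jE_{ij}(z),\qquad E_{ji}(z^{i\to y})=0\quad(j\in[t],\ y\in H).\tag{11}$$
These conditions read only that line.

Let $T_1,\dots,T_b$ partition $[B]$ into sets of size $\kappa$. The test of a plane $P$ accepts if all lines in the two directions of $P$, within the box it may read, are valid. It runs in time $\mathrm{poly}(N)$.

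**Completeness.** Extend a solution $w$ of (10) componentwise to $C_0^{\otimes t}$. Since $C_0$ contains the constants, the functions $z\mapsto w(z^{i\to y})$ also have components in $C_0^{\otimes t}$. Hence $E_i(z)=Q_{i,z}(w[i,z])$ has components in $C^{\otimes t}$, and it vanishes on $H^t$.

Let $\Pi:C\to C$ restrict a word to $H$ and then apply a fixed linear extension. Let $\Pi_j$ apply $\Pi$ in direction $j$. Put
$$E_{ij}=(1-\Pi_j)\Pi_{j-1}\cdots\Pi_1E_i.$$
Then $E_{ij}(z)=0$ whenever $z_j\in H$. Moreover,
$$\sum_jE_{ij}=E_i-\Pi_t\cdots\Pi_1E_i=E_i.$$
So all lines are valid.

**Soundness.** Suppose that, for some $u$, more than half of the lines in every direction are valid. In each equation of (11), the difference of the two sides, as a function of $z$, has components in $(C_0^{*13})^{\otimes t}$. This code has relative distance at least $(1-\epsilon)^t>1/2$, so all the differences vanish identically. On $H^t$ this gives (10), and the formula is satisfiable.

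Therefore, if the formula is unsatisfiable, every $u$ has a direction $i$ in which at least half of the lines are invalid. For any $j\ne i$, the planes with directions $i,j$ divide these lines evenly among their tests. At least half of those tests fail, which is at least a $1/t^2$ fraction of all tests.

### 6.4 Parameters

We have $b^{t-2}=\Theta(k)$ and $b^t\le k^{1+\theta}\le N^{1-\theta^2}$. Hence $M$, $\sigma$ and $\nu$ are all $\Theta(N/b^t)$. In particular, $\nu\ge5t$ when $K$ is large.

The logarithm of the number of columns required by Theorem 6 is
$$O(\log k+B^2\sigma)=O(N/k),$$
and
$$\log R=\nu-1=\Omega(N/k^{1+\theta}).$$
Since $n\ge2^{N^\theta}$, the running time is $\mathrm{poly}(n)$. A sufficiently large $K$ proves Theorem 2. ∎
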